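\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Symmetry without Kelvin transform in critical nonlocal problems of direction-dependent order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study positive solutions of
\[
(P)\qquad Iu=u^p\quad\text{in }\R^N,
\]
where $I$ is a scale invariant nonlocal operator whose kernel is symmetric and monotone in each variable. The operator may be anisotropic, and its order may depend on the coordinate direction. For the critical exponent we show that every locally bounded solution, and every solution with one singular point, is symmetric and strictly decreasing in each variable about some point and obeys a universal pointwise bound. No decay, global boundedness or finite energy is assumed. This extends the symmetry theorem of Caffarelli, Gidas and Spruck to operators with no conformal invariance. The proof rests on upper and lower bounds for a nonnegative defect in the Pohozaev identity.
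\end{abstract}

{\footnotesize
\begin{center}
\textit{Keywords.} Anisotropic Nonlocal Operators $\cdot$ Critical Exponent $\cdot$ Symmetry of Entire Solutions
\end{center}}

\section{Introduction}

Let $N\ge2$ and $p>1$. This paper is concerned with the problem
\[
(P)\qquad Iu=u^p,\quad u>0\qquad\text{in }\R^N
\]
for nonlocal operators of the form
\[
I\varphi(x)=\frac12\int_{\R^N}\bigl(2\varphi(x)-\varphi(x+z)-\varphi(x-z)\bigr)J(z)\,dz .
\]
For the Laplacian and the critical Sobolev exponent, Caffarelli, Gidas and Spruck \cite{CGS} proved that all solutions with at most one singular point are radial. Their theorem imposes no condition at infinity, which is what makes it usable in blow-up analysis. The missing information at infinity is supplied by the Kelvin transform.

Jarohs and Weth \cite{JW} showed that, in bounded sets, symmetry in nonlocal problems requires neither isotropy nor explicit formulas: it suffices that the kernel be symmetric and monotone in the direction considered. We prove that the same is true of the theorem of \cite{CGS}, although the Kelvin transform is no longer available.

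Fix orders $\alpha_1,\dots,\alpha_N\in(0,2)$, and put $\alpha:=\max_i\alpha_i$, $a_i:=\alpha/\alpha_i\ge1$ and
\[
d:=\sum_i a_i,\qquad \delta_\lambda x:=(\lambda^{a_1}x_1,\dots,\lambda^{a_N}x_N),\qquad \|x\|:=\max_i|x_i|^{1/a_i}.
\]
Our assumptions on the kernel are the following.
\begin{enumerate}
\item[$(J1)$] $J:\R^N\setminus\{0\}\to(0,\infty)$ is locally Lipschitz, and $J(\delta_\lambda z)=\lambda^{-d-\alpha}J(z)$ for $\lambda>0$.
\item[$(J2)$] For every $i$, the kernel $J$ is even in $z_i$ and strictly decreasing in $|z_i|$.
\end{enumerate}
The symbol of $I$ is then comparable to $\sum_i|\xi_i|^{\alpha_i}$, and the critical exponent is
\[
p_*:=\frac{d+\alpha}{d-\alpha}.
\]
If all orders agree, then $d=N$. A \emph{solution of $(P)$} is an a.e.\ positive function $u\in L^p_{loc}(\R^N)$ with $\int u(x)(1+\|x\|)^{-d-\alpha}dx<\infty$ and $\int u\,I\varphi=\int u^p\varphi$ for all $\varphi\in C_c^\infty(\R^N)$. It is \emph{regular} if it is locally bounded, and \emph{singular} if it is locally bounded in $\R^N\setminus\{0\}$ but not regular. We call a function \emph{symmetric decreasing about $x_0$} if, for every $i$, it is even in $(x-x_0)_i$ and strictly decreasing in $|(x-x_0)_i|$.

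\begin{thm}\label{main}
Assume $(J1)$, $(J2)$ and $p=p_*$. Then every regular or singular solution $u$ of $(P)$ is symmetric decreasing about some point $x_0$, with $x_0=0$ in the singular case, and
\begin{equation}\label{univ}
u(x)\le C\|x-x_0\|^{-\frac{d-\alpha}2}\qquad\text{for }x\ne x_0,
\end{equation}
where $C$ depends only on $J$. Moreover, a regular solution is comparable at infinity either to $\|x\|^{-(d-\alpha)}$ or to $\|x\|^{-\frac{d-\alpha}{2}}$.
\end{thm}

\begin{rem}
The assumptions hold for the kernels $|z|_s^{-N-\alpha}$, where $|z|_s=(\sum_i|z_i|^s)^{1/s}$ and $1\le s<\infty$. These are the scale invariant members of the class in \cite[Corollary 1.3]{JW}. They also hold for the kernels $\bigl(\sum_i|z_i|^{N+\sigma_i}\bigr)^{-1}$, $\sigma_i\in(0,2)$, of Caffarelli, Leit\~ao and Urbano \cite{CLU}. Arbitrary orders $\alpha_i$ are realized by $\bigl(\sum_i|z_i|^{s/a_i}\bigr)^{-(d+\alpha)/s}$ with $s\ge\max_ia_i$.
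\end{rem}

We do not know whether the slower rate in Theorem \ref{main} occurs for some kernel. Near the fractional Laplacian we can exclude it and obtain uniqueness.

\begin{cor}\label{unique}
Let $\alpha\in(0,2)$, $p=\frac{N+\alpha}{N-\alpha}$ and $J(z)=|z|_s^{-N-\alpha}$. If $s$ is sufficiently close to $2$, then every regular solution of $(P)$ lies in $L^{p+1}(\R^N)$, and any two of them agree up to translation and scaling.
\end{cor}

For the fractional Laplacian, symmetry and the explicit form of regular solutions are due to Chen, Li and Ou \cite{CLO} and Li \cite{Li}; for singular solutions see \cite{CJSX}. These proofs use conformal invariance. Moving planes have been applied to anisotropic operators, see e.g.\ \cite{DY}, but in $\R^N$ that method needs information on the decay of $u$ in order to start. To our knowledge, Theorem \ref{main} is new for every operator in our class which is not a linear image of the fractional Laplacian.

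One of our estimates also gives the counterpart of the Liouville theorem of Gidas and Spruck \cite{GS}. Earlier results for anisotropic kernels, such as \cite{BDG,KL}, concern supersolutions and hence the smaller range $p\le\frac{N}{N-\alpha}$.

\begin{thm}\label{sub}
Assume $(J1)$, $(J2)$ and $1<p<p_*$. Then $(P)$ has no regular solution.
\end{thm}

We decompose the superlevel sets of $u$ into intervals along parallel lines. Translating such intervals is the principle of continuous Steiner symmetrization, see Brock \cite{Br} and, for interaction energies, Carrillo, Hittmeir, Volzone and Yao \cite{CHVY}. Stretching them leads to the identity \eqref{euler} below. For the Newtonian kernel, this idea was introduced in the proof of the Lane--Emden conjecture by OpenAI \cite{OAI}. It was carried over to fractional problems by Mei and Wei \cite{MW} and Wang and Xie \cite{WX}. Closest to our work, Guo, Hu, Peng and Yuan \cite{GHPY} used interval comparison to classify the solutions of the critical Lane--Emden system; see \cite{HJZZ} for singular solutions. All these papers treat rotation invariant operators.

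For such operators one can average over all directions, and long intervals are then rare. We have only $N$ directions, and a solution could concentrate along any of them. Our first new ingredient is a truncated form of \eqref{euler} in which long intervals contribute with a favorable sign. It bounds a \emph{defect}, which measures how far the midpoints of the intervals are from coinciding, by a subcritical norm of $u$. The second ingredient is that two separated points of concentration always produce a fixed amount of defect. Here we use the doubling argument of \cite{PQS} and a local Pohozaev identity in the manner of Schoen's blow-up analysis, cf.\ \cite{JLX}, but we need no classification of limit profiles. The two bounds together give a universal estimate, from which we deduce that the defect vanishes.

In Section \ref{s2} we pass to an integral equation. Section \ref{s3} contains the upper bound for the defect and the proof of Theorem \ref{sub}, and Section \ref{s4} the lower bound. Theorem \ref{main} is proved in Section \ref{s5} and Corollary \ref{unique} in Section \ref{s6}.

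\section{Preliminaries}\label{s2}

Since $a_i\ge1$, the function $\|x-y\|$ is a metric. We write $B_r(x)$ for its open balls and $B_r=B_r(0)$. These are boxes of volume $2^Nr^d$.

\begin{lemma}\label{green}
Assume $(J1)$ and $(J2)$. Then there is a function $G$ such that
\begin{enumerate}
\item[$(G1)$] $G:\R^N\setminus\{0\}\to(0,\infty)$ is locally Lipschitz and $G(\delta_\lambda z)=\lambda^{\alpha-d}G(z)$,
\item[$(G2)$] $G$ is symmetric decreasing about $0$,
\end{enumerate}
and every solution of $(P)$ satisfies $u=G*u^p$ a.e.
\end{lemma}

\begin{proof}
The symbol $\psi(\xi)=\int(1-\cos\xi\cdot z)J(z)\,dz$ is continuous, positive for $\xi\ne0$, and satisfies $\psi(\delta_\lambda\xi)=\lambda^\alpha\psi(\xi)$. Hence $e^{-t\psi}$ is the Fourier transform of a smooth probability density $k_t(x)=t^{-d/\alpha}k_1(\delta_{t^{-1/\alpha}}x)$. We put $G:=\int_0^\infty k_t\,dt$.

The class of finite measures $\nu\ge0$ which are even in $x_i$ and satisfy $\partial_i\nu\le0$ in $\{x_i>0\}$ is closed under weak limits. The convolution of two functions in this class belongs to it, and is strictly decreasing in $|x_i|$ if one factor is and the other is nonzero. This follows by decomposing the factors into centered intervals on each line. Write $J=J'+J''$ with $J'=J/(1+J)\in L^1(\R^N)$. Both parts satisfy $(J2)$, and
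\[
k_t=e^{-t\int J'}\sum_{n\ge0}\frac{t^n}{n!}\,k_t''*(J')^{*n},
\]
where the density $k''_t$ is the weak limit, as $m\to\infty$, of the compound Poisson laws with jump intensity $t\min\{J'',m\}$. Thus $k_t$ is symmetric decreasing, and in particular positive.

Let $W:=(1+\|x\|)^{-d-\alpha}$, so that $W*W\le CW$. Fix $0<\eps<\frac{\alpha}{4d}$. With a smooth even cutoff, write $J=J_0+J_1$, where $J_0=0$ for $|z|\ge\eps$ and $J_1=0$ near $0$. Then $J_1+|\nabla J_1|\le CW$, and for $t\le1$ we have
\[
k_t=e^{-t\int J_1}(k_t^0+k_t^0*\nu_t),\qquad \nu_t:=\sum_{n\ge1}\frac{t^n}{n!}J_1^{*n}\ge tJ_1,\qquad \nu_t+|\nabla\nu_t|\le CtW .
\]
Here $k^0_t$ is the density associated with the symbol $\psi_0$ of $J_0$. This symbol is entire, and $\operatorname{Re}\psi_0(\xi\pm \mathrm{i}\theta e_j)\ge\psi(\xi)-Ce^{2\eps\theta}$ for $\theta\ge0$. Shifting the contour in the inversion formula gives
\[
k^0_t(x)+|\nabla k^0_t(x)|\le C(1+\theta)\,t^{-2d/\alpha}\exp\bigl(Cte^{2\eps\theta}-\theta|x_j|\bigr)\qquad\text{for } t\le 1.
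\]
The choice $t=\theta=1$ yields $k_1+|\nabla k_1|\le CW$. Also $k_1\ge cW$, because $k_1>0$ and $k_1\ge c\,k_1^0*J_1$. The choice $e^{2\eps\theta}=1/t$ yields $|\nabla k_t(x)|\le C$ for $\|x\|\ge1$ and $t\le1$. By scaling, $k_t(x)\le C\min\{t^{-d/\alpha},t\|x\|^{-d-\alpha}\}$, and $|\nabla k_t|\le Ct^{-d/\alpha}$ for $t\ge1$. Now $(G1)$ and $(G2)$ follow.

If $\varphi\ge0$ is smooth and its derivatives of order at most two are $O(W)$, then $I\varphi=O(W)$. By truncation, such $\varphi$ are admissible test functions in $(P)$. We use $k_t*\varphi$ with $0\le\varphi\in C_c^\infty(\R^N)$ and integrate in $t$ to get
\[
u=k_T*u+\int_0^Tk_t*u^p\,dt\qquad\text{a.e.}
\]
As $T\to\infty$, the function $k_T*u$ decreases to a limit $H$. This limit is constant, since $|\partial_i\log(k_T*u)|\le CT^{-a_i/\alpha}$. Finally $u\ge G*u^p\ge H^p\int G$ and $\int G=\infty$, so $H=0$.
\end{proof}

Until the end of Section \ref{s5} we use only $(G1)$, $(G2)$, $a_i\ge1$ and $0<\alpha<d$. Thus Theorems \ref{main} and \ref{sub} also hold for integral equations of higher order. From now on $1<p\le p_*$, and a \emph{solution} is an a.e.\ finite function $u:\R^N\to(0,\infty]$ with $u=G*u^p$ everywhere. It is \emph{regular in} an open set if it is locally bounded there.

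By $(G1)$, the function $G$ is comparable to $\|z\|^{\alpha-d}$, and $|\partial_iG|\le C\|z\|^{\alpha-d-a_i}$. Constants $C,c>0$ do not depend on $u$ unless stated otherwise. Up to and including Lemma \ref{neck}, they depend on $G$ only through these bounds. We put
\[
\beta:=\frac{\alpha}{p-1},\qquad \rho(x):=u(x)^{-1/\beta}.
\]
If $u$ is a solution, so is $r^\beta u(x_0+\delta_r\,\cdot)$. For $p=p_*$ we have $2\beta=d-\alpha$ and $\beta(p+1)=d$.

\begin{lemma}\label{tail}
Let $0<\gamma<\beta<M$. For every solution $u$, all $x$ and all $r>0$,
\begin{gather}
\int_{B_r(x)}u^p\le Cr^{d-\alpha-\beta},\qquad \int_{\|z\|\ge r}G(z)u^p(x-z)\,dz\le Cr^{-\beta},\label{t1}\\
\int\|z\|^\gamma G(z)u^p(x-z)\,dz\le Cu(x)^{1-\gamma/\beta},\qquad \int\min\{1,\|z\|\}^MG(z)u^p(x-z)\,dz\le C.\label{t2}
\end{gather}
\end{lemma}

\begin{proof}
The number $m=\int_{B_r(x)}u^p$ is finite, and $u\ge cr^{\alpha-d}m$ in $B_r(x)$. Thus $m\ge cr^d(r^{\alpha-d}m)^p$, which is the first bound. The second follows by summing over dyadic annuli. The tail integral in \eqref{t1} is therefore at most $\min\{u(x),Cr^{-\beta}\}$. Integrating this against $\gamma r^{\gamma-1}dr$ on $(0,\infty)$, and against $Mr^{M-1}dr$ on $(0,1)$, gives \eqref{t2}.
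\end{proof}

We recall the \emph{iteration lemma} \cite[Lemma 6.1]{Gi}: if $\phi\ge0$ is bounded on $[s_0,s_1]$ and $\phi(s)\le\frac12\phi(t)+L(t-s)^{-m}$ whenever $s_0\le s<t\le s_1$, then $\phi(s_0)\le C_mL(s_1-s_0)^{-m}$.

\begin{lemma}\label{harnack}
If a solution satisfies $u\le Lr^{-\beta}$ in $B_r(x)$, then it is Lipschitz in $B_{r/2}(x)$, and
\[
u+\sum_ir^{a_i}|\partial_iu|\le C_L\inf_{B_{r/2}(x)}u\qquad\text{a.e.\ in }B_{r/2}(x).
\]
\end{lemma}

\begin{proof}
Let $B_r(x)=B_1$ and $T:=\int(1+\|y\|)^{\alpha-d}u^p\,dy$, so that $u\ge cT$ in $B_1$. For $\sigma\le1$ we can write $G=G_0+G_1$ with nonnegative parts, where $G_0$ is supported in $B_\sigma$ and
\[
\int G_0\le C\sigma^\alpha,\qquad G_1+|\nabla G_1|\le C\sigma^{-2d}(1+\|z\|)^{\alpha-d}.
\]
Let $w$ be either $u$ or a difference quotient of $u$ with small step. For $\frac12\le s<t\le\frac34$ and $\sigma\le t-s$, the equation gives
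\[
\sup_{B_s}|w|\le CL^{p-1}\sigma^\alpha\sup_{B_t}|w|+C\sigma^{-2d}T .
\]
Take $\sigma$ to be a small multiple of $t-s$ and apply the iteration lemma.
\end{proof}

\begin{cor}\label{quantum}
If $p=p_*$ and $u$ is regular in $B_{3\rho(x)}(x)$, with $\rho(x)>0$, then $\int_{B_{2\rho(x)}(x)}u^{p+1}\ge c$.
\end{cor}

\begin{proof}
Starting from $y=x$, replace $y$ by a point $y'\in B_{\rho(y)}(y)$ with $\rho(y')<\rho(y)/2$ as long as one exists. All points stay in $B_{2\rho(x)}(x)$, so the process stops. At the end $u\le2^\beta u(y)$ in $B_{\rho(y)}(y)\subset B_{2\rho(x)}(x)$. By Lemma \ref{harnack}, $u\ge c\rho(y)^{-\beta}$ in $B_{\rho(y)/2}(y)$.
\end{proof}

\section{The defect associated with the coordinate directions}\label{s3}

We begin on the real line. Let $g$ be even, Lipschitz and strictly decreasing to $0$ on $(0,\infty)$. For intervals $E=(b-l,b+l)$ and $E'=(b'-l',b'+l')$ put $V_{E'}:=g*1_{E'}$ and $\Gamma=\Gamma(E,E'):=\int_EV_{E'}$. We consider
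\[
P:=\partial_l\Gamma=V_{E'}(b-l)+V_{E'}(b+l),\qquad F:=-\partial_b\Gamma=V_{E'}(b-l)-V_{E'}(b+l),
\]
as well as $P':=\partial_{l'}\Gamma$ and $D:=(b-b')F$. By translation invariance, $F$ is antisymmetric in $(E,E')$. Since $V_{E'}(s)$ is a strictly decreasing function of $|s-b'|$, we have $D\ge0$, with equality only if $b=b'$. By the chain rule, $\Gamma^\sharp:=\frac{d}{d\lambda}\big|_{\lambda=1}\Gamma(\lambda E,\lambda E')$ satisfies
\begin{equation}\label{euler}
lP+l'P'=\Gamma^\sharp+D .
\end{equation}
Note that $\Gamma^\sharp$ is obtained from $\Gamma$ by replacing $g(s)$ with $2g(s)+sg'(s)$.

For $\Lambda>0$ let $E_\Lambda$ be the interval with midpoint $b$ and half-length $(l-\Lambda)^+$.

\begin{lemma}\label{pair}
Let $\tilde\Gamma$ be defined like $\Gamma$, with $g$ replaced by $\tilde g(s):=\int_{|s|}^\infty\min\{1,r/\Lambda\}|g'(r)|\,dr$. Then
\[
\min\{l,\Lambda\}P+\min\{l',\Lambda\}P'\ \ge\ \Gamma^\sharp+1_{\{l,l'\le\Lambda\}}D-\Gamma(E_\Lambda,E'_\Lambda)-20\,\tilde\Gamma .
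\]
\end{lemma}

\begin{proof}
All terms are linear in $g=\int_0^\infty1_{(-r,r)}|g'(r)|\,dr$. So we may assume $g=1_{(-r,r)}$ and $\tilde\Gamma=\min\{1,r/\Lambda\}\Gamma$; the identity \eqref{euler} remains valid. The function $\omega(s):=|E\cap(E'+s)|$ is $1$-Lipschitz, and
\[
\Gamma=\int_{-r}^r\omega,\qquad \Gamma^\sharp=2\Gamma-r\bigl(\omega(r)+\omega(-r)\bigr)\le\min\{2\Gamma,\ \Gamma+r^2\}.
\]
The claim follows from \eqref{euler} if $l,l'\le\Lambda$. Otherwise we may assume $l>\Lambda$. We may also assume $r<\Lambda/10$, since the right hand side is nonpositive for larger $r$. Denote the left hand side by $S$.

If $l'\le\Lambda-r$, then \eqref{euler} gives
\[
S-\Gamma^\sharp=\bigl(\Lambda+(b-l)-b'\bigr)V_{E'}(b-l)+\bigl(\Lambda+b'-(b+l)\bigr)V_{E'}(b+l).
\]
This is nonnegative, because $V_{E'}(s)=0$ for $|s-b'|\ge\Lambda$.

Now let $l'>\Lambda-r$ and $\sigma:=|\{s\in(-r,r):\omega(s)>0\}|$. Then $P+P'=2\sigma$, so $S\ge2(\Lambda-r)\sigma$. If $\omega(0)\le\Lambda/2$, we get $\Gamma^\sharp\le2\Gamma\le(\Lambda+2r)\sigma\le S$. If $\omega(0)>\Lambda/2$, then $\sigma=2r$ and $\Gamma\ge r\Lambda/2$. Since $|E_\Lambda\cap(E_\Lambda'+s)|=(\omega(s)-2\Lambda)^+$, we conclude that
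\[
\Gamma^\sharp-\Gamma(E_\Lambda,E_\Lambda')\le4\Lambda r+r^2\le S+5r^2\le S+10\,\tilde\Gamma.\qedhere
\]
\end{proof}

Fix $i$ and write $x=(x_i,x')$. Let $h\ge0$ be continuous outside a locally finite set. We disregard the lines through this set. A \emph{chord} of $h$ in direction $i$ is a triple $(x',t,E)$, where $t>0$ and $E$ is a component of $\{s:h(s,x')>t\}$. We identify it with the segment $E\times\{x'\}$ when convenient. Note that $h=t$ at its endpoints.

The chords carry the $\sigma$-finite measure $\mu_i$ given by $dx'dt$ and the counting measure on components. (For measurability, label a component by its first point in an enumeration of $\mathbb{Q}$.) For $\phi\ge0$ we have
\begin{equation}\label{cake}
\int\Bigl(\int_E\phi(s,x',t)\,ds\Bigr)d\mu_i=\int_{\R^N}\int_0^{h(x)}\phi(x,t)\,dt\,dx .
\end{equation}
For two bounded chords on different lines $x'$ and $y'$, we define $\Gamma,P,F,D$ with $g=G(\cdot,x'-y')$. If $h$ has compact support, \eqref{cake} gives $\int V_{E'}(s)\,d\mu_i(E')=(G*h)(s,x')$.

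\begin{defi}
The \emph{defect} of a solution $u$ in an open set $U$ is
\[
\cD(u,U):=\sum_{i=1}^N\iint D\,d\mu_i\,d\mu_i\ \in[0,\infty],
\]
where the integrals extend over all pairs of bounded chords of $u^p$ with closure in $U$.
\end{defi}

Under $u\mapsto r^\beta u\circ\delta_r$, the quantity $D$ is multiplied by $r^{d-\alpha-2a_i}$ and $\mu_i$ by $r^{p\beta-d+a_i}$. So the defect is scale invariant for $p=p_*$. We now fix
\[
\gamma:=\min\Bigl\{\frac12,\frac{d-\alpha}4\Bigr\},\qquad\theta:=\frac\gamma\beta\in(0,1),\qquad q:=p+1-\theta,
\]
and we write
\[
\cX(x,r):=r^{\beta q-d}\int_{B_r(x)}u^q,\qquad h_{i,\lambda}(x):=\inf_{|s|\le\lambda^{a_i}}h(x+se_i).
\]
For $p=p_*$ we have $d-\beta q=\gamma$. If $h$ is continuous with compact support, the chords of $h_{i,\lambda}$ in direction $i$ are the nonempty intervals $E_\Lambda$, where $\Lambda=\lambda^{a_i}$.

\begin{prop}\label{upper}
If $u$ is a solution which is regular in $B_3$, then
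\[
(p_*-p)\int_{B_1}u^{p+1}+\cD(u,B_1)+\sum_i\int_{B_1}u_{i,1}^{p+1}\le CX,\qquad\text{where } X:=1+\int_{B_2}u^q .
\]
\end{prop}

\begin{proof}
\emph{Step 1: Localization.} Let $1\le r<R\le2$ and $\Delta:=R-r$. Choose $0\le\zeta\le1$ with $\zeta=1$ on $B_{r+\Delta/2}$, $\zeta=0$ outside $B_R$ and $|\zeta(x)-\zeta(y)|\le2\|x-y\|/\Delta$. Fix $M>\beta$ with $M(1-\frac1p)\ge1$, and put $h:=\zeta^Mu^p$ and $\chi:=\zeta^{M(1-1/p)}$. Then $\chi h^{1/p}=\zeta^Mu$ and
\[
|\zeta^M(x-z)-\zeta^M(x)|\le C\Delta^{-M}\bigl(\zeta^{M-1}(x)\|z\|^\gamma+\min\{1,\|z\|\}^M\bigr).
\]
Since $\zeta^{M-1}u^{1-\theta}\le h^{(1-\theta)/p}$, it follows from \eqref{t2} that
\begin{equation}\label{approx}
|G*h-\chi h^{1/p}|\le\cR(h)\quad\text{in }\R^N,\qquad\text{where }\cR(t):=C\Delta^{-M}\bigl(1+t^{(1-\theta)/p}\bigr).
\end{equation}
Note that $\int h\,\cR(h)\le C\Delta^{-M}X$, and that $|\chi(x)-\chi(y)|\le L\|x-y\|$ with $L:=2M/\Delta$.

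\emph{Step 2: Summation over pairs of chords.} Fix $i$, let $0<\lambda\le1$ and $\Lambda=\lambda^{a_i}$, and put
\[
T_i:=\int_0^\lambda\int_{\R^N}h_{i,\sigma}^{1+1/p}\,dx\,d\sigma .
\]
For $g=G(\cdot,z')$, the function $\tilde g$ of Lemma \ref{pair} satisfies
\[
\tilde g(z_i)\le C\lambda^{-\gamma}\int_{|z_i|}^\infty\|(s,z')\|^{\gamma+\alpha-d-a_i}\,ds\le C\lambda^{-\gamma}\|z\|^\gamma G(z).
\]
We integrate Lemma \ref{pair} over all pairs of chords of $h$ and use \eqref{t2}. This gives
\begin{equation}\label{sum}
\int h\,\bigl[(2G+z_i\partial_iG)*h\bigr]+\cD_i^\lambda\le2S_i+\int h_{i,\lambda}\,(G*h_{i,\lambda})+C\lambda^{-\gamma}X .
\end{equation}
Here $\cD_i^\lambda$ is the integral of $D$ over the pairs with $l,l'\le\Lambda$, and
\[
S_i:=\int\min\{l,\Lambda\}\sum_\pm(G*h)(b\pm l,x')\,d\mu_i .
\]
At the endpoints of a chord, $G*h\le\chi t^{1/p}+\cR(t)$ by \eqref{approx}. Moreover,
\[
\min\{l,\Lambda\}\sum_\pm\chi(b\pm l,x')\le\int_{E\setminus E_\Lambda}\bigl(\chi+L\operatorname{dist}(s,\partial E)^{1/a_i}\bigr)ds\le\int_{E\setminus E_\Lambda}\chi\,ds+L\int_0^\lambda|E_{\sigma^{a_i}}|\,d\sigma .
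\]
Hence \eqref{cake} yields
\begin{equation}\label{ends}
S_i\le\frac p{p+1}\int\chi\bigl(h^{1+1/p}-h_{i,\lambda}^{1+1/p}\bigr)+LT_i+\int h\,\cR(h).
\end{equation}
Next, $(G*h_{i,\lambda})(x)\le(G*h)(x+se_i)$ for every $|s|\le\Lambda$. Choosing $s$ with $h(x+se_i)=h_{i,\lambda}(x)$, we get $G*h_{i,\lambda}\le(\chi+L\lambda)h_{i,\lambda}^{1/p}+\cR(h_{i,\lambda})$ from \eqref{approx}. Since $h_{i,\sigma}$ is nonincreasing in $\sigma$,
\begin{equation}\label{long}
\int h_{i,\lambda}\,(G*h_{i,\lambda})\le\int\chi h_{i,\lambda}^{1+1/p}+LT_i+\int h\,\cR(h).
\end{equation}
We insert \eqref{ends} and \eqref{long} into \eqref{sum}, multiply by $a_i$ and sum over $i$. By homogeneity, $\sum_ia_i(2G+z_i\partial_iG)=(d+\alpha)G$. Using the lower bound for $G*h$ in \eqref{approx}, we arrive at
\begin{equation}\label{master}
\kappa\int\chi h^{1+1/p}+\sum_ia_i\Bigl(\cD_i^\lambda+\frac{p-1}{p+1}\int\chi h_{i,\lambda}^{1+1/p}\Bigr)\le\frac C\Delta\sum_iT_i+C(\Delta^{-M}+\lambda^{-\gamma})X,
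\end{equation}
where $\kappa:=d+\alpha-\frac{2pd}{p+1}=\frac{(d-\alpha)(p_*-p)}{p+1}\ge0$.

\emph{Step 3: Absorption.} The function
\[
Y(r):=\sup_{0<\lambda\le1}\lambda^\gamma\sum_i\int_{B_r}u_{i,\lambda}^{p+1}
\]
is bounded on $[1,2]$, and $\sum_iT_i\le2\lambda^{1-\gamma}Y(R)$. Let $\lambda_0:=(\eps\Delta)^2$ with $0<\eps\le\frac12$. For $\lambda\le\lambda_0$ we have $\chi=1$ and $h_{i,\lambda}=u_{i,\lambda}^p$ on $B_r$. For $\lambda\ge\lambda_0$ we have $u_{i,\lambda}\le u_{i,\lambda_0}$. As $\gamma\le\frac12$, \eqref{master} gives
\[
Y(r)\le C\eps Y(R)+C_\eps\Delta^{-M}X.
\]
For small $\eps$, the iteration lemma yields $Y(\frac32)\le CX$. Finally we use \eqref{master} with $r=\lambda=1$ and $R=\frac32$. Chords of $u^p$ with closure in $B_1$ are chords of $h$ with $l\le1$, so the claim follows.
\end{proof}

\begin{lemma}\label{absorb}
Suppose there are $K\ge2$ and $\vartheta\in(0,1)$ such that $\cX(0,1)\le C(1+\cX(0,K))^\vartheta$ for all solutions which are regular in $B_{2K}$. Then $\cX(x,r)\le C$ for all solutions which are regular in $B_{3r}(x)$.
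\end{lemma}

\begin{proof}
Let $u$ be regular in $B_3$. Then $S:=\sup\{\cX(x,r):\|x\|+2r\le2\}$ is finite. Each ball $B_r(x)$ in this supremum is covered by a bounded number of balls $B_s(y)$ with $y\in B_r(x)$ and $s=r/(2K)$. Since $\|y\|+2Ks\le2$, we have $\cX(y,s)\le C(1+S)^\vartheta$. Thus $S\le C(1+S)^\vartheta$, and $S\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sub}]
By Proposition \ref{upper} and H\"older's inequality, Lemma \ref{absorb} applies with $K=2$ and $\vartheta=\frac q{p+1}$. Hence $\int_{B_1}u^{p+1}\le C$ for all regular solutions. By scaling, $\int_{B_R}u^{p+1}\le CR^{d-\beta(p+1)}\to0$ as $R\to\infty$, a contradiction.
\end{proof}

\emph{In the rest of the paper, $p=p_*$.} Suppose that $u$ is regular in $\{R/16<\|x\|<3R\}$. Applying Proposition \ref{upper} on balls of radius $R/16$, we find a constant $C_1$ with
\begin{equation}\label{ann}
\sum_i\int_{B_{2R}\setminus B_{R/4}}u_{i,R/16}^{p+1}\le C_1\bigl(1+\cX(0,3R)\bigr).
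\end{equation}
If $\cD(u,\R^N)=0$, there is a point $x_0$ such that, for every $i$, almost all bounded chords in direction $i$ have midpoint $(x_0)_i$. We call $x_0$ a \emph{center} of $u$. The defect does not see unbounded chords, but \eqref{ann} rules them out.

\begin{lemma}\label{rigid}
There is $c_0\in(0,1]$ with the following property. Let $u$ be a solution which is regular outside a locally finite set, with $\cD(u,\R^N)=0$ and center $0$. Suppose that $\sup_{R>0}(1+R)^{-d}\cX(0,R)<\infty$, and that \eqref{ann} holds for all $R>R_0$, where $R_0\ge0$. Then $u$ is symmetric decreasing about $0$ and regular in $\R^N\setminus\{0\}$. If $R_0=0$, then $\rho(x)\ge c_0\|x\|$ for all $x$.
\end{lemma}

\begin{proof}
Let $x\in B_R\setminus B_{R/2}$. Choose $i$ with $|x_i|\ge(R/2)^{a_i}$, and put $\Lambda=(R/16)^{a_i}$. For almost every $x$, almost every chord through $x$ in direction $i$ is unbounded or has midpoint $0$. In both cases it contains one of the two segments from $x$ to $x\pm2\Lambda e_i$. Hence $u(x)\le\max_\pm u_{i,R/16}(x\pm\Lambda e_i)$, and \eqref{ann} gives
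\begin{equation}\label{annen}
\int_{B_R\setminus B_{R/2}}u^{p+1}\le2C_1\bigl(1+\cX(0,3R)\bigr)\qquad\text{for }R>R_0 .
\end{equation}
Let $X^*(R):=1+\sup_{r\le R}\cX(0,r)$. H\"older's inequality on dyadic annuli and \eqref{annen} give $X^*(R)\le C_2X^*(3R)^{q/(p+1)}$ for all $R$, where $C_2$ does not depend on $u$ if $R_0=0$. Since $X^*$ grows at most polynomially, iteration shows that $X^*\le C_2^{(p+1)/\theta}$. So the left hand side of \eqref{annen} is bounded for $R>R_0$.

It follows that unbounded chords form a null set, as otherwise this integral would grow at least like $R^{a_i}$ for some $i$. Thus $u(s,x')=\int V_{E'}(s)\,d\mu_i$, where almost all $E'$ are centered at $0$. Therefore $u$ is even in $s$, and strictly decreasing in $|s|$ where it is finite. Suppose that $\xi_i>0$, say. Then $u$ is regular near $\xi-se_i$ for some $s\in(0,\xi_i)$, hence near $\xi$ by monotonicity.

Finally let $R_0=0$. By scaling and symmetry it suffices to consider a point with $\|x\|=x_i=1$ and $\rho(x)\le\frac1{12}$. On the segment $\{(s,x'):(3/4)^{a_i}\le s\le1\}$ we have $\rho\le\rho(x)$. This segment contains the centers of at least $c/\rho(x)$ disjoint balls of radius $2\rho(x)$, all lying in $B_2\setminus B_{1/2}$. Corollary \ref{quantum} and \eqref{annen} now give $\rho(x)\ge c_0$.
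\end{proof}

\section{A lower bound for the defect}\label{s4}

For a solution $u$ and $r>0$ we put
\[
m(r):=r^{-\beta}\int_{B_r}u^p,\qquad\tau(r):=r^\beta\int_{\R^N\setminus B_r}\|y\|^{-2\beta}u^p\,dy,\qquad\Phi:=m+\tau .
\]
By \eqref{t1}, $\Phi\le C$. If $u$ is regular near $\partial B_r$, then $\Phi$ is $C^1$ near $r$ and
\begin{equation}\label{ode}
r\Phi'(r)=\beta\bigl(\tau(r)-m(r)\bigr).
\end{equation}

\begin{lemma}\label{neck}
For every $A\ge1$ there are $\eps_0,C_0>0$ with the following property. Let $u$ be a solution with $0<\rho(0)\le r_0$ and $u(x)\le\min\{u(0),A^\beta\|x\|^{-\beta}\}$ in $B_{6r_0}$. If $\Phi(r_0)<\eps_0$, then
\[
\tau(r_0)\le C_0\Phi(r_0)^p\le\tfrac14\Phi(r_0).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{prod}
m(r)\tau(r)\le C\Phi(r)^{p+1}\qquad\text{for }r\le r_0 .
\end{equation}
By scaling, let $r=1$ and write $\Phi=\Phi(1)$. The equation gives $\int_{B_6}u\le C\Phi$. By Lemma \ref{harnack} on the balls $B_{\|x\|/2}(x)$, for each $\sigma\in(0,\frac12)$ we have
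\begin{equation}\label{small}
u+|\nabla u|\le C_\sigma\Phi\qquad\text{for }\sigma\le\|x\|\le4 .
\end{equation}
Let $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Put $f:=\chi u^p$, $H:=u-G*f$ and $Z:=\sum_ia_ix_i\partial_i+\beta$. The function $f$ is Lipschitz, and $\int f\,(G*f)$ is invariant under $f\mapsto\lambda^{p\beta}f\circ\delta_\lambda$. Differentiating at $\lambda=1$ gives $\int f\,Z(G*f)=0$. Since $\beta(p+1)=d$, an integration by parts yields
\begin{equation}\label{poho}
\int f\,ZH=\int\chi u^pZu=-\frac1{p+1}\int u^{p+1}\sum_ia_ix_i\partial_i\chi\le C\Phi^{p+1}.
\end{equation}
The source $(1-\chi)u^p$ of $H$ vanishes in $B_1$, so $H\ge cH(0)$ and $|\nabla H|\le CH(0)$ in $B_{1/2}$. We may thus fix $\sigma$, independently of $u$, such that $ZH\ge cH(0)$ in $B_\sigma$. Moreover $H+|\nabla H|\le C\Phi$ in $B_2$. To see this, split the source smoothly into a part in $B_4$, whose Lipschitz norm is at most $C\Phi^p$ by \eqref{small}, and a part outside $B_3$, for which we differentiate $G$. Now \eqref{small} and \eqref{poho} give
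\[
H(0)\int_{B_\sigma}u^p\le C\Phi^{p+1},\qquad m(1)\le\int_{B_\sigma}u^p+C\Phi^p,\qquad\tau(1)\le CH(0)+C\Phi^p,
\]
and \eqref{prod} follows.

Consequently $\min\{m,\tau\}\le C_0\Phi^p$ on $(0,r_0]$. By Lemma \ref{harnack}, $\Phi(\rho(0))\ge m(\rho(0))\ge c$. Choose $\eps_0\le c$ with $C_0\eps_0^{p-1}\le\frac14$. If the claim failed, we would have $m(r_0)<\tau(r_0)$, that is, $\Phi'(r_0)>0$. The minimum of $\Phi$ on $[\rho(0),r_0]$ would then be attained in the interior. There $\Phi<\eps_0$ and $m=\tau=\Phi/2$ by \eqref{ode}, which is impossible.
\end{proof}

We fix $A:=4/c_0$, with $c_0$ from Lemma \ref{rigid}. Two points $x\ne y$ are called \emph{separated} if $\|x-y\|\ge A\max\{\rho(x),\rho(y)\}$.

\begin{prop}\label{lower}
There are $K\ge2$ and $\eta>0$ with the following property. If $x,y$ are separated, $\ell=\|x-y\|$, and $u$ is regular in $B_{K\ell}(x)$, then $\cD(u,B_{K\ell}(x))\ge\eta$.
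\end{prop}

\begin{proof}
Suppose that for every $n\ge2$ there is a counterexample $u_n$ with $K=3n$ and $\eta=1/n$. If there is a separated pair $(\tilde x,\tilde y)$ with $\tilde x\in B_{n\ell}(x)$ and $\|\tilde x-\tilde y\|\le\ell/2$, it is again a counterexample, and we pass to it. This process stops, since $u_n$ is bounded on the initial ball $B_{2n\ell}(x)$. After scaling, the final pair is $(0,y_n)$ with $\|y_n\|=1$, and
\begin{equation}\label{big}
u_n(0)\ge A^\beta,\qquad u_n(y_n)\ge A^\beta,\qquad\cD(u_n,B_{3n})\le1/n .
\end{equation}
No two points of $B_n$ at distance at most $\frac12$ are separated. Hence, if $\xi$ is a maximum point of $u_n$ in a closed ball $B\subset B_n$ of radius at most $\frac14$, then
\begin{equation}\label{iso}
u_n(x)\le A^\beta\|x-\xi\|^{-\beta}\qquad\text{in }B .
\end{equation}

Take a cover of $\R^N$ by balls of radius $\frac14$ with bounded overlap. Along a subsequence, $y_n\to y$, and the maximum points in each closed ball converge. Their limits form a locally finite set $S$. By \eqref{iso}, Lemma \ref{harnack} and $\beta q<d$, we may assume that $u_n\to u$ locally uniformly in $\R^N\setminus S$ and in $L^q_{loc}(\R^N)$. By \eqref{t1}, $u=G*u^p$ outside $S$, and we define $u$ on $S$ by this formula. So either $u\equiv0$ or $u$ is a solution.

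\emph{Claim 1: There is $x_0$ with $u(x)\le(c_0\|x-x_0\|)^{-\beta}$ for all $x\neq x_0$.}

We may assume $u>0$. On a line which misses $S$, the function $u^p$ has at most countably many local minimum values. At every other level $t$, each bounded chord of $u^p$ is the limit of chords of $u_n^p$ on the same line and at the same level. Fatou's lemma and \eqref{big} therefore give $\cD(u,\R^N)=0$. Let $x_0$ be a center. The inequality \eqref{ann}, taken about $x_0$, passes to the limit for all $R$, again by Fatou's lemma. By \eqref{iso}, $\cX(x_0,R)\le C(1+R)^d$. So Lemma \ref{rigid} proves Claim 1.

Call $w\in\{0,y\}$ \emph{low} if $u\le(3A/4)^\beta$ near $w$. One of the two points has distance at least $\frac12$ from $x_0$, and it is low by Claim 1. Fix $r_1\le\frac16$ such that $\overline{B_{r_1}(w)}\cap S\subset\{w\}$ for both points, and let $\xi_n^w$ be a maximum point of $u_n$ in $\overline{B_{r_1}(w)}$.

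\emph{Claim 2: If $w$ is low, then $\xi_n^w\to w$. Moreover, for each $r_0\le r_1/7$ and large $n$, the function $u_n(\xi_n^w+\cdot)$ satisfies the pointwise assumptions of Lemma \ref{neck}.}

If $u_n(\xi^w_n)$ were bounded along a subsequence, that subsequence would converge uniformly near $w$, contrary to \eqref{big}. So $u_n(\xi_n^w)\to\infty$, which forces $\xi_n^w\to w$. Claim 2 now follows from \eqref{iso}.

Let $m_n^w,\tau_n^w,\Phi_n^w$ be the values of $m,\tau,\Phi$ at $r_0$ for $u_n(\xi_n^w+\cdot)$. If $w$ is low, then by \eqref{t1} they converge to the values for $u(w+\cdot)$.

Suppose first that $u>0$, and let $w$ be low. For $u(w+\cdot)$ and $r\to0$, we have $m(r)=O(r^{d-\beta})=o(r^\beta)$, while $r^{-\beta}\tau(r)$ has a finite positive limit. Thus $\Phi(r_0)<\eps_0$ and $\tau(r_0)>\Phi(r_0)/4$ for small $r_0$. For large $n$ this contradicts Lemma \ref{neck}.

If $u\equiv0$, both points are low. With $r_0=r_1/7$ we have $\Phi_n^w\to0$. For large $n$, Lemma \ref{neck} gives $\tau_n^w\le C_0(\Phi_n^w)^p$ and $m_n^w\ge\frac34\Phi_n^w$. On the other hand, $\tau_n^0\ge c\,m_n^y$ and $\tau_n^y\ge c\,m_n^0$ by definition, with $c$ independent of $n$. Hence
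\[
0<\Phi_n^0+\Phi_n^y\le C(\Phi_n^0+\Phi_n^y)^p,
\]
which is impossible for large $n$.
\end{proof}

\section{Proof of the main symmetry result}\label{s5}

We first combine the two bounds for the defect. Let $K_1:=4K+2$.

\begin{lemma}\label{count}
If $u$ is regular in $B_{K_1}$ and $j\ge0$ is an integer, then the set $U_j:=\{x\in B_2:\rho(x)\le2^{-j}\}$ is covered by at most $C(j+1)(1+\cD(u,B_{K_1}))$ balls of radius $A2^{-j}$.
\end{lemma}

\begin{proof}
Let $\Pi\subset U_j$ be a maximal set of points at mutual distance at least $A2^{-j}$. It suffices to bound $\#\Pi$, and we may assume $\#\Pi\ge2$. Any two points of $\Pi$ are separated. For $x\in\Pi$, let $\ell(x)\in[2^{-j},4)$ be the distance to its nearest neighbor in $\Pi$. By Proposition \ref{lower}, the ball $B_{K\ell(x)}(x)\subset B_{K_1}$ has defect at least $\eta$.

The points for which $\ell(x)$ lies in a given interval $[s,2s)$ have mutual distance at least $s$. Their balls therefore have bounded overlap, and there are at most $C\cD(u,B_{K_1})$ of them. Only $j+2$ such intervals are needed.
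\end{proof}

\begin{prop}\label{morrey}
If $u$ is regular in $B_{6r}(x)$, then $\cX(x,2r)+\cD(u,B_r(x))\le C$.
\end{prop}

\begin{proof}
Let $u$ be regular in $B_{4K_1}$, and put $\cD_0:=1+\cD(u,B_{K_1})$ and $\vartheta:=1-\frac\gamma{2d}$. By Lemma \ref{count}, $|U_j|\le C|U_j|^\vartheta\le C\bigl(2^{-jd}(j+1)\cD_0\bigr)^\vartheta$. Since $\beta q=d-\gamma$, we get
\[
\int_{B_1}u^q\le C+C\sum_{j\ge0}2^{j(d-\gamma)}|U_j|\le C\cD_0^\vartheta\sum_{j\ge0}(j+1)2^{-j\gamma/2}\le C\bigl(1+\cX(0,2K_1)\bigr)^\vartheta,
\]
where the last step uses Proposition \ref{upper}. Lemma \ref{absorb} now bounds $\cX$, and Proposition \ref{upper} bounds the defect.
\end{proof}

We now prove Theorem \ref{main}. Let $u$ be a solution which is regular in $\R^N\setminus\{0\}$. Applying Proposition \ref{morrey} on small balls covering dyadic annuli, and summing, we obtain
\begin{equation}\label{glob}
\cX(0,R)\le C\qquad\text{for all }R>0 .
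\end{equation}

\emph{Claim 1: There is $\zeta\in C_c^\infty(B_2)$, with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$, such that $h:=(\zeta u)^p$ satisfies $G*h=h^{1/p}+\Psi$, where $|\Psi|+|\nabla\Psi|\le C$ in a ball containing the support of $\zeta$.}

Cover $B_2\setminus B_1$ by a bounded number of small balls. By Lemma \ref{count} and Proposition \ref{morrey}, for large $j$ the set $\{x\in B_2\setminus B_1:\rho(x)\le2^{-j}\}$ is covered by $C(j+1)$ balls of radius $A2^{-j}$. The values of $\|x\|$ on this set lie in $C(j+1)$ intervals of length $2A2^{-j}$. Fix $j$ such that their total length is at most $\frac12$. We find $\sigma>0$, independent of $u$, and $r\in[1,2-5\sigma]$ such that $u\le C$ for $r<\|x\|<r+5\sigma$. By Lemma \ref{harnack}, $|\nabla u|\le C$ for $r+\sigma\le\|x\|\le r+4\sigma$.

Choose $\zeta\in C_c^\infty(B_{r+3\sigma})$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{r+2\sigma}$ and $|\nabla\zeta|\le C$. Then
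\[
\Psi=(1-\zeta)u-G*\bigl((1-\zeta^p)u^p\bigr).
\]
Split the source into a uniformly Lipschitz part supported in $B_{r+4\sigma}$ and a part vanishing in $B_{r+7\sigma/2}$. For the latter, differentiate $G$ and use \eqref{t1}. This proves the bound in $B_{r+3\sigma}$.

\emph{Claim 2: $\cD(u,\R^N)=0$.}

Fix $i$ and $s>0$. Let $\cC_+$ be the set of chords of $h$ in direction $i$ with midpoint $b>s$, and $\cC_-$ the set of the remaining ones. The right endpoint of a chord in $\cC_+$ lies in $\{x_i>s\}$, where $h$ is bounded and Lipschitz. So the level $t$ is bounded on $\cC_+$, and $\mu_i(\cC_+)\le\int_{\{x_i>s\}}|\partial_ih|<\infty$ by the area formula. As $|F|\le P$, Claim 1 gives
\[
\int_{\cC_+}\int|F|\,d\mu_i\,d\mu_i\le\int_{\cC_+}(2t^{1/p}+C)\,d\mu_i<\infty .
\]
By antisymmetry, the integral of $F$ over $\cC_+\times\cC_+$ vanishes. Since $h$ takes the same value at both ends of a chord, we conclude from Claim 1, \eqref{cake} and \eqref{t1} that
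\[
\int_{\cC_+}\int_{\cC_-}F\,d\mu_i\,d\mu_i=\int_{\cC_+}\bigl(\Psi(b-l,x')-\Psi(b+l,x')\bigr)d\mu_i\le C\int h\le C .
\]
The constant depends neither on $u$ nor on $s$, and $F>0$ on $\cC_+\times\cC_-$. We apply this to $R^\beta u\circ\delta_R$ and $R^{-a_i}s$, and scale back. For the pairs of chords of $u^p$ with closure in $B_R$, we obtain
\[
\iint_{\{b'\le s<b\}}F\,d\mu_i\,d\mu_i\le CR^{-a_i}.
\]
Letting $R\to\infty$ shows that the pairs of bounded chords with $b'\le s<b$ form a null set. By reflection, so do the pairs with $b<-s\le b'$. Taking all rational $s>0$, we get $b=b'$ for almost all pairs. This proves Claim 2.

Let $x_0$ be a center of $u$. By \eqref{glob} and \eqref{ann}, Lemma \ref{rigid} applies to $u(x_0+\cdot)$ with large $R_0$. Hence $u$ is symmetric decreasing about $x_0$ and regular outside $x_0$. If $u$ is singular, this forces $x_0=0$; otherwise we translate $x_0$ to the origin. Now Lemma \ref{rigid} applies with $R_0=0$ and gives \eqref{univ}.

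It remains to determine the decay of a regular solution. The pointwise assumptions of Lemma \ref{neck} hold for all $r_0\ge\rho(0)$. By \eqref{small} and $G(x-y)\ge c\max\{\|x\|,\|y\|\}^{-2\beta}$, the value $u(x)$ is comparable to $\|x\|^{-\beta}\Phi(\|x\|)$. If $\Phi\ge\eps_0$ on $[\rho(0),\infty)$, then $u$ is comparable to $\|x\|^{-\beta}$ at infinity.

Otherwise $\Phi(r_0)<\eps_0$ for some $r_0\ge\rho(0)$. As long as $\Phi<\eps_0$, Lemma \ref{neck} and \eqref{ode} give
\[
r\Phi'\le-\beta\Phi+2\beta C_0\Phi^p\le-\tfrac\beta2\Phi .
\]
Hence $\Phi(r)\le\eps_0(r_0/r)^{\beta/2}$ for all $r\ge r_0$. Inserting this into the first inequality gives $\Phi(r)\le C(r_0/r)^\beta$, so that
\begin{equation}\label{fast}
u(x)\le Cr_0^\beta\|x\|^{-2\beta}\qquad\text{for }\|x\|\ge r_0 .
\end{equation}
The matching lower bound follows from $u\ge G*(1_{B_1}u^p)$. Theorem \ref{main} is proved. \qed

\section{Proof of the uniqueness result}\label{s6}

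We prove Corollary \ref{unique}. Let $s_n\to2$, and let $G_n$ be associated with the kernel $|z|_{s_n}^{-N-\alpha}$. The upper bounds in the proof of Lemma \ref{green} are uniform in $n$, and the symbols converge. Hence $G_n\to G=c|z|^{\alpha-N}$ locally uniformly in $\R^N\setminus\{0\}$, with uniform Lipschitz bounds. Consequently $c_0$, $\eps_0$ and the constant in \eqref{fast} can be chosen independently of $n$.

Let $u_n$ be regular solutions. By Theorem \ref{main}, we may normalize them to be symmetric decreasing about $0$ with $u_n(0)=1$. By Lemmas \ref{tail} and \ref{harnack}, a subsequence converges locally uniformly to a positive solution $U=G*U^p$ with $U(0)=\max U=1$. By \cite{CLO}, the only such solution is $U=(1+b_0|x|^2)^{-\beta}$, where $b_0>0$ is determined by $G$. For $U$ we have $\Phi(r)\to0$ as $r\to\infty$. So there is a fixed $r_0\ge1$ with $\Phi(r_0)<\eps_0$ for $u_n$ and all large $n$. By \eqref{fast},
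\[
u_n(x)\le C(1+|x|)^{\alpha-N}.
\]
Since the sequences were arbitrary, this proves the first assertion.

Suppose that $v_n\ne u_n$ are further normalized solutions. Then $w_n:=(u_n-v_n)/\sup|u_n-v_n|$ satisfies $w_n=G_n*(V_nw_n)$, where $0\le V_n\le C(1+|x|)^{-2\alpha}$ and $V_n\to pU^{p-1}$ pointwise. The functions $w_n$ are therefore equicontinuous and tend to zero at infinity uniformly in $n$. A subsequence converges uniformly to an even function $w$ with
\[
w=G*(pU^{p-1}w),\qquad\sup|w|=1,\qquad w(0)=0 .
\]
By \cite{DPS}, every bounded solution of this linearized equation is a linear combination of $\partial_1U,\dots,\partial_NU$ and $x\cdot\nabla U+\beta U$. The first $N$ functions are odd, and the last is even and nonzero at the origin. Thus $w\equiv0$, a contradiction. \qed

\end{document}
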